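\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\lra}{\leftrightarrow}

\begin{document}

\title[Critical parameters on transient graphs]
{Critical parameters of random interlacements and of the free field on transient graphs of bounded degree}
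\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random interlacements; Gaussian free field; percolation; isomorphism theorem; local times}

\begin{abstract}
Let $G$ be a transient graph of bounded degree. Let $u_*$ be the critical intensity for the percolation of the vacant set of random interlacements on $G$, and $h_*$ the critical height for the level sets of the Gaussian free field. We prove that $h_*$ and $u_*$ are bounded below by positive constants depending only on the maximal degree, and that $h_*<\sqrt{2u_*}$ whenever $h_*$ is finite. On every transient quasi-transitive graph, including $\Z^d$ for $d\ge3$, we obtain $0<h_*<\sqrt{2u_*}<\infty$. This extends results of Teixeira 2009, Lupu 2016, Sznitman 2016, and Drewitz, Pr\'evost \& Rodriguez 2018.
\end{abstract}

\maketitle

\section{Introduction}

The sites that a random walk leaves unvisited form one of the basic models of percolation with long range dependence. Their geometry governs the fragmentation of a torus and the disconnection of a cylinder, and Sznitman \cite{Sz10} introduced random interlacements to describe it. An older model with similar correlations is given by the level sets of the Gaussian free field \cite{BLM}. Both models are defined on any transient graph. This paper is about the first question one can ask in that generality: does a phase transition take place at a positive and finite value of the parameter?

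\subsection{Vacant set and level sets.}
Let $G=(V,E)$ be an infinite, connected, locally finite graph, with a conductance $c_e=c_{xy}>0$ on each edge $e=\{x,y\}$. Set $c_x=\sum_y c_{xy}$, and write $B(x,r)$ for the closed balls of the graph distance $d$. We assume that the random walk with transition matrix $P(x,y)=c_{xy}/c_x$ is transient, and we denote its Green function by
\[ g(x,y)=\frac1{c_y}\sum_{n\ge0}P^n(x,y). \]
For a finite set $A$, $\capa(A)$ is the effective conductance between $A$ and infinity. We consider two families of random subsets of $V$.
\begin{itemize}
\item {\bf The vacant set.} Random interlacements at level $u\ge0$ are a Poisson cloud of doubly infinite trajectories of the walk \cite{Sz10,Te}. The set $\cV^u$ where their total local time vanishes has its law determined by
\[ \P[A\subset\cV^u]=\exp(-u\capa(A)),\qquad A\subset V\text{ finite}. \]
\item {\bf The level sets.} The free field $(\varphi_x,x\in V)$ is the centered Gaussian process with covariance $g$. Its level set above $h\in\R$ is $\{\varphi>h\}$.
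\end{itemize}
We say that a random set percolates if it has an infinite connected component with positive probability. The critical parameters are
\[ u_*=\sup\{u\ge0:\ \cV^u\text{ percolates}\},\qquad h_*=\sup\{h:\ \{\varphi>h\}\text{ percolates}\}. \]
The arguments of Bricmont, Lebowitz \& Maes \cite{BLM} and of Lupu \cite{Lu} give
\begin{equation}\label{weak}
0\le h_*\le\sqrt{2u_*}\le\infty .
\end{equation}

\subsection{Main result.}
We want to know when the three inequalities in \eqref{weak} are strict. The results known to us use special features of the graph.
\begin{itemize}
\item On $\Z^d$, $d\ge3$, the bounds $0<u_*<\infty$ are due to Sznitman \cite{Sz10} and Sidoravicius \& Sznitman \cite{SiSz}. The finiteness of $h_*$ was proved in \cite{BLM} for $d=3$, and in \cite{RS} for all $d$. Its positivity was obtained in \cite{RS} for large $d$, and for all $d$ by Drewitz, Pr\'evost \& Rodriguez \cite{DPR1}.
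\item On trees, Sznitman \cite{Sz16} proved $0<h_*<\sqrt{2u_*}$ in the regular case. Wider classes of trees are treated in \cite{AS,DGP}.
\item Teixeira \cite{Te} proved $u_*<\infty$ on non-amenable graphs, and $u_*>0$ on products $G'\times\Z$ where $G'$ satisfies a six-dimensional isoperimetric inequality. Products with polynomial growth were studied in \cite{Sz12a}. The closest result to ours is in \cite{DPR2}. There, $h_*>0$ and $0<u_*<\infty$ are proved under regular polynomial volume growth, regular polynomial decay of $g$, and an isoperimetric condition.
\end{itemize}
To the best of our knowledge, two problems remained open. The first is whether $h_*>0$ and $0<u_*<\infty$ on every transient Cayley graph, for instance on the lamplighter group or on a group of intermediate growth. The second is whether the inequality $h_*<\sqrt{2u_*}$, found on trees in \cite{Sz16,AS}, holds on $\Z^d$. We answer both in the affirmative.

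Some notation is needed for the upper bound. Let $Q=(\mathrm{Id}+P)/2$ be the lazy walk. For $j\ge0$, set
\begin{equation}\label{gj}
g_j(x,y)=\frac1{2c_y}\sum_{\lfloor 2^{j-1}\rfloor\le n<2^j}Q^n(x,y),
\end{equation}
and $\sigma_j^2=\sup_x g_j(x,x)$, $v_j=\sup_x|B(x,2^j)|$. Our assumptions are the following.
\begin{description}
\item[(H1)] $G$ is transient.
\item[(H2)] There is $\Delta<\infty$ such that $c_e\ge1$ for every edge and $c_x\le\Delta$ for every vertex. For unit conductances, this says that the degrees are at most $\Delta$. After a rescaling, it covers any graph of bounded degree whose conductances are bounded away from $0$ and $\infty$.
\item[(H3)] $\Sigma:=\sum_{j\ge0}\sigma_j\sqrt{\log v_j}$ is finite. This is used only in the last item below.
\end{description}

\begin{theo}\label{main}
Assume {\bf (H1--2)}.
\begin{enumerate}
\item There is $h_0>0$, depending only on $\Delta$, such that $h_*\ge h_0$ and $u_*\ge h_0^2/2$. More precisely, for any $o\in V$ and $0\le h<h_0$,
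\begin{equation}\label{theta}
\P\big[o\lra\infty\text{ in }\cV^{h^2/2}\big]\ge\P\big[o\lra\infty\text{ in }\{\varphi>h\}\big]\ge\P\big[|\varphi_o|\le h_0-h\big].
\end{equation}
\item If $h_*<\infty$, then $h_*<\sqrt{2u_*}$.
\item If {\bf (H3)} holds, then $\sqrt{2u_*}\le10\,\Sigma$.
\end{enumerate}
Every transient quasi-transitive graph with unit conductances satisfies {\bf (H1--3)}. On such a graph, therefore,
\begin{equation}\label{strict}
0<h_*<\sqrt{2u_*}<\infty .
\end{equation}
\end{theo}

\begin{rem}
The bound on the degrees cannot be removed from (1). Take the tree whose vertices of generation $k$ have $k+2$ children. There are $(n+1)!$ self-avoiding paths of length $n$ from the root, and each has capacity of order $n^2$, so that $u_*=h_*=0$. Some assumption is also needed in (3), since $u_*=\infty$ for $\Z^3$ with a half-line attached. We do not claim that {\bf (H3)} is optimal. Nor do we obtain the estimates on the size of finite clusters which \cite{DPR2} provides for its class of graphs.
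\end{rem}

\subsection{Ideas of the proof. Related work.}
We follow the strategy that Castell, Laurent \& M\'elot \cite{CLM} apply to self-intersection local times. The walk is moved to a finite graph, and an isomorphism theorem of Dynkin type replaces its local times by the square of a Gaussian process whose covariance is the Green function. All the estimates are then made on the Gaussian side. The forms of the isomorphism suited to the zero set of the local times are due to Sznitman \cite{Sz12b} and Lupu \cite{Lu}, and are recalled in Theorem \ref{iso}.

Following \cite{Lu}, extend $\varphi$ continuously along the edges. At a height $h>0$ we then have three percolation models, each contained in the next:
\begin{itemize}
\item the edges along which $\varphi$ stays above $h$;
\item the vertices where $\varphi>h$;
\item the vacant set $\cV^{h^2/2}$.
\end{itemize}
The first model makes sense for every $h$, and it percolates as soon as $h<0$. We interpolate between consecutive models with two parameters $p$ and $q$, and we show that the connection probabilities $\Theta$ satisfy
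\[ -\partial_h\Theta\le C\,\partial_p\Theta\qquad\text{and}\qquad-\partial_h\Theta\le C\,\partial_q\Theta , \]
uniformly in the volume. Each inclusion therefore raises the critical height by a definite amount.

This is the enhancement scheme of Aizenman \& Grimmett \cite{AG}. It requires local changes of the configuration near a pivotal point, at a bounded cost. For the free field, the cost depends on the values at the neighboring sites. Since pivotality can have an arbitrarily small probability, conditioning on it might make these values very large. The main new point of the paper is that this does not happen (Lemma \ref{two} and Proposition \ref{tight}). Positive values are handled by an exploration which reveals one whole sign cluster at a time, so that an exact two-point formula applies at each step. Negative values are handled by a monotone comparison and a maximum principle. That last argument is close to the bounds of Schramm \& Sheffield \cite{SS} for the planar field along an interface. We also mention \cite{DWW}, where the first two models are compared in the plane by other means.

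For the upper bound, the isomorphism shows that at a vacant site one of two free fields is large. The idea of linking interlacements to the level sets of $|\varphi|$ in this way appears in \cite{Ro}. We combine it with the finite range decomposition used in \cite{DGRSY}.

\medskip
Section \ref{prelim} collects facts about the free field. The first two items of Theorem \ref{main} are proved in Section \ref{LB}, assuming Lemma \ref{two} and Proposition \ref{tight}. These are proved in Section \ref{pivot}. Section \ref{UB} contains the third item and the case of quasi-transitive graphs.

\section{Preliminary results on the free field}\label{prelim}

Until the end of Section \ref{pivot} we assume {\bf (H1--2)}. We fix $o\in V$, integers $R\ge1$ and $L\ge R+3$, and a number $H\ge1$. The height $h$ always lies in $[-H,H]$. The letter $C$ denotes constants which depend only on $\Delta$ and $H$. We write $a^\pm=\max(\pm a,0)$.

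\subsection{The field on the cable graph.}
Let $\Lambda=B(o,L)$. Contract $V\setminus\Lambda$ to a single vertex $\partial$, erase the loops, and set $\bar V=\Lambda\cup\{\partial\}$. Let $\varphi^\Lambda$ be the Gaussian field on $\bar V$ with $\varphi^\Lambda_\partial=0$ and density proportional to
\[ \exp\Big(-\frac12\sum_{e=\{x,y\}}c_e(\varphi_x-\varphi_y)^2\Big). \]
Its covariance increases to $g$ as $L\to\infty$. The cable graph is obtained by replacing each edge $e$ by a closed segment of length $1/c_e\le1$. We extend $\varphi^\Lambda$ to these segments by independent Brownian bridges, and we set
\[ \psi=\varphi^\Lambda-h . \]
A vertex $x$ is called positive or negative according to the sign of $\psi_x$. An edge is \emph{cut} if $\psi$ vanishes somewhere on it. A vertex is \emph{isolated} if all its edges are cut. Given the values at the vertices, the edges are cut independently, with probabilities
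\begin{equation}\label{re}
r_e=\exp\big(-2c_e(\psi_x\psi_y)^+\big),\qquad e=\{x,y\}.
\end{equation}

\subsection{Sign clusters and the Markov property.}
For $w\in\bar V$, the \emph{sign cluster} $K_w$ is the closure of the connected component of $w$ in $\{\psi\ne0\}$, taken in the cable graph. If $\psi_w=0$, we set $K_w=\{w\}$. To \emph{reveal} $K_w$ means to observe this set and the field on it. We use the strong Markov property of the cable field \cite[Section 3]{Lu} in the following form.

\begin{prop}\label{markov}
Reveal successively the sign clusters of finitely many vertices, each choice being a function of the previous observations. Let $K$ be the union of these clusters. Given the observations, $\psi$ outside $K$ is a cable free field with boundary value $0$ on the boundary of $K$, and $-h$ at $\partial$ if $\partial\notin K$.
\end{prop}

We denote this conditional law by $\P_K$. Under $\P_K$, $\psi_y$ is Gaussian, and its mean is at most $|h|$ in absolute value. Its variance is an effective resistance, so it is at most the cable distance from $y$ to $K$.

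Let $w,y$ be vertices outside $K$, and assume that $w=\partial$ or $\partial\in K$. Once $K_w$ is revealed, $\psi_y$ is a centered Gaussian variable on the event $\{y\notin K_w\}$. Hence, for $f(s)=s$ and for $f(s)=\sgn s$,
\begin{equation}\label{odd}
\E_K\big[f(|\psi_y|);\,y\in K_w\big]=\E_K\big[f(\psi_y)\sgn\psi_w\big].
\end{equation}
This is the computation behind the two-point formula of \cite{Lu}.

\subsection{Isomorphism theorems.}
Run the continuous time walk on $\bar V$ with jump rates $c_{xy}$, starting from $\partial$, until it has spent a time $u$ at $\partial$. Let $\cV^u_\Lambda$ be the set of vertices it has not visited. For $A\subset\Lambda$, $-u^{-1}\log\P[A\subset\cV^u_\Lambda]$ is the effective conductance between $A$ and $\partial$, which tends to $\capa(A)$ as $L\to\infty$. By inclusion-exclusion, $\cV^u_\Lambda$ converges in law to $\cV^u$ on every finite set.

Both parts of the next statement come from the generalized second Ray--Knight theorem of \cite{EKMRS}.

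\begin{theo}\label{iso}
Let $u>0$.
\begin{enumerate}
\item (Sznitman \cite{Sz12b}.) Let $(\ell^u_x,x\in V)$ be the local times of random interlacements at level $u$, normalized to have mean $u$, so that $\cV^u=\{\ell^u=0\}$. Let $\gamma$ be an independent free field on $G$. Then $\ell^u+\frac12\gamma^2$ has the same law as $\frac12(\varphi-\sqrt{2u})^2$.
\item (Lupu \cite[Section 6]{Lu}; see \cite{LST} and \cite[Section 3]{Zh} for finite graphs.) If $h=\sqrt{2u}$, then $\psi$ and $\cV^u_\Lambda$ can be coupled so that every vertex outside $K_\partial$ belongs to $\cV^u_\Lambda$.
\end{enumerate}
\end{theo}

\subsection{Isolated vertices.}
For $x\in\Lambda$, let $\rho_x$ be the density of $\psi_x$ at $0$, and let $Z_x=\sum_y c_{xy}|\psi_y|$. Note that $x$ is isolated when $\psi_x=0$.

\begin{lemma}\label{isolated}
Let $F\ge0$ depend only on the values of $\psi$ at the vertices other than $x$, and on which of the edges not incident to $x$ are cut. Then, for either choice of sign,
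\begin{align}
\E[F;\,x\text{ isolated},\,\pm\psi_x>0]&=\tfrac12\,\E[F;\,x\text{ isolated}],\label{i1}\\
\E[F|\psi_x|;\,x\text{ isolated},\,\pm\psi_x>0]&\le\E[F;\,x\text{ isolated},\,\pm\psi_x>0],\label{i2}\\
\rho_x\,\E[F\mid\psi_x=0]&\le2\,\E[F(\sqrt\Delta+Z_x);\,x\text{ isolated}].\label{i3}
\end{align}
\end{lemma}

\begin{proof}
We have $(s-b)^2+4(sb)^+=(|s|+|b|)^2$. By \eqref{re} it follows that, for $f\ge0$,
\[ \E[Ff(\psi_x);\,x\text{ isolated}]=\rho_x\,\E\Big[F\int_\R f(s)\,e^{-c_xs^2/2-|s|Z_x}\,ds\ \Big|\ \psi_x=0\Big]. \]
The weight in the integral is even, which gives \eqref{i1}. After normalization, it gives $|s|$ a mean at most $c_x^{-1/2}\le1$, whence \eqref{i2}. It is at least $e^{-1}$ for $|s|\le(\sqrt\Delta+Z_x)^{-1}$. Taking $f=1$ and replacing $F$ by $F(\sqrt\Delta+Z_x)$, we get \eqref{i3}.
\end{proof}

The last tool is Holley's inequality, in the form given by Preston \cite{Pr}.

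\begin{prop}\label{holley}
Let $f_1,f_2$ be probability densities on $\R^n$ such that
\[ f_1(\alpha\vee\beta)\,f_2(\alpha\wedge\beta)\ge f_1(\alpha)\,f_2(\beta)\qquad\text{for all }\alpha,\beta\in\R^n, \]
where $\vee$ and $\wedge$ are taken coordinatewise. Then $f_1$ stochastically dominates $f_2$.
\end{prop}

\section{Critical parameters lower bounds}\label{LB}

In this section we prove the first two items of Theorem \ref{main}.

\subsection{An interpolating model.}
Let $p,q\in[0,1]$. We \emph{mark} each edge with probability $p$ and each vertex of $\Lambda$ with probability $q$, independently of each other and of $\psi$.
\begin{itemize}
\item A vertex is \emph{open} if it is positive, or if it is isolated and marked.
\item An edge is \emph{open} if it is uncut with positive ends, or if it is marked with open ends.
\end{itemize}
Set $O=\{o\}$ and $T=\bar V\setminus B(o,R)$. Let $\cA$ be the event that a path of open edges joins $O$ to $T$, and let
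\[ \Theta(h,p,q)=\P[\cA]. \]
The event $\cA$ is a function of the signs, cuts and marks inside $B(o,R+2)$. The function $\Theta$ is a polynomial in $(p,q)$, and its coefficients are smooth in $h$ because they are Gaussian convolutions.

The link with our problem is given by three inequalities:
\begin{align}
\Theta(h,0,0)&\ge\P[|\varphi_o|\le|h|]&&\text{for }h<0,\label{e1}\\
\Theta(h,p,0)&\le\Theta(h,1,0)=\P[o\lra T\text{ in }\{\varphi^\Lambda>h\}],\label{e2}\\
\Theta(h,1,q)&\le\P[o\lra T\text{ in }\cV^{h^2/2}_\Lambda]&&\text{for }h>0.\label{e3}
\end{align}
In \eqref{e2}, which is immediate, the level set is a set of vertices. For \eqref{e1}, note that $o\in K_\partial$ implies $\cA$, and that \eqref{odd} with $K=\emptyset$ gives
\[ \P[o\in K_\partial]=\E[\sgn\psi_o]=\P[|\varphi^\Lambda_o|\le|h|]\ge\P[|\varphi_o|\le|h|]. \]
For \eqref{e3}, note that when $h>0$ the vertices of $\Lambda\cap K_\partial$ are negative and not isolated. They are therefore not open, and Theorem \ref{iso}(2) applies.

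\subsection{The field near a pivotal point.}
For $A\subset\bar V$, let $\cC(A)$ be the set of open vertices joined to $A$ by a path of open edges, possibly of length zero. The next two statements are proved in Section \ref{pivot}. They hold for every fixed configuration of the marks, hence also after averaging over the marks.

\begin{lemma}\label{two}
Let $A,A'\subset\bar V$ with $\partial\in A\cup A'$, and let $x,y\in\Lambda$ be neighbors. Let $\cH$ be the intersection of an event determined by $\cC(A)$ with one of the two events $\{x\in\cC(A)\}$, $\{x\text{ isolated}\}$. Set $\cG=\cH\cap\{y\in\cC(A')\setminus\cC(A)\}$. Then
\[ \E[\psi_y^+;\,\cG]\le2H\,\P[\cG]. \]
\end{lemma}

Define $\cC_x(A)$ as $\cC(A)$, but using only paths which do not contain $x$. Say that $x$ \emph{touches} $A$ if $x\in A$ or if $x$ has a neighbor in $\cC_x(A)$. For $x\in B(o,R+1)$, set
\[ \cN_x=\{x\text{ is isolated},\ x\text{ touches }O\text{ and }T,\ \cC_x(O)\cap\cC_x(T)=\emptyset\}, \]
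and set $\cN_x=\emptyset$ for the other vertices. The last condition in $\cN_x$ says that no open path from $O$ to $T$ avoids $x$, so it can be read from either of the two sets. When $x$ is isolated, $\cN_x$ depends neither on $\psi_x$, nor on the marks of $x$ and of its edges. In particular Lemma \ref{isolated} applies to it.

\begin{prop}\label{tight}
For every $x\in B(o,R+1)$ and every neighbor $z$ of $x$,
\[ \E[|\psi_z|;\,\cN_x]\le C\,\P[\cN_x]. \]
\end{prop}

\subsection{Differential inequalities.}

\begin{prop}\label{diff}
There is $C_0=C_0(\Delta,H)\ge1$ such that, for $|h|\le H$ and $p,q\in[0,1/2]$,
\begin{align}
-\partial_h\Theta(h,p,0)&\le C_0\,\partial_p\Theta(h,p,0),\label{d1}\\
-\partial_h\Theta(h,1,q)&\le C_0\,\partial_q\Theta(h,1,q).\label{d2}
\end{align}
\end{prop}

\begin{proof}
By continuity, it is enough to consider almost every $h$.

\smallskip\noindent
{\it The derivative in $h$.} Let $\Phi(\psi)$ be the conditional probability of $\cA$ given the values at the vertices. When the signs are fixed, $\Phi$ is a multilinear function of the $r_e$. Thus $h\mapsto\Phi(\varphi^\Lambda-h)$ is piecewise smooth, with jumps at the a.s.\ distinct points $h=\varphi^\Lambda_x$. For $e=\{x,y\}$, $|\partial_hr_e|$ equals $2c_e|\psi_x+\psi_y|r_e$ if $\psi_x\psi_y>0$, and vanishes if $\psi_x\psi_y<0$. Moreover $r_e\to1$ as $\psi_x\to0$. This leads us to introduce two events.
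\begin{itemize}
\item $\cP_e$: the ends of $e$ have the same sign, $e$ is cut, and declaring it uncut changes the indicator of $\cA$.
\item $\cQ_x$, defined when $\psi_x=0$: $\cA$ occurs if $x$ is declared positive, and fails if $x$ is declared negative.
\end{itemize}
We write the increment of $\Phi$ over an interval of heights as the integral of its derivative plus the sum of its jumps, and we take expectations. For almost every $h$, this gives
\begin{equation}\label{russo}
-\partial_h\Theta\le2\Delta\sum_{e=\{x,y\}}\E[|\psi_x+\psi_y|;\,\cP_e]+\sum_x\rho_x\,\P[\cQ_x\mid\psi_x=0].
\end{equation}

On $\cQ_x$, when $x$ is declared positive, there is an open path from $O$ to $T$, and every such path contains $x$. Hence $\cN_x$ occurs. Since the edges at $x$ are all cut, one of them is marked, which has probability at most $\Delta p$ independently of $\cN_x$. By \eqref{i3} and Proposition \ref{tight},
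\begin{equation}\label{jump}
\rho_x\,\P[\cQ_x\mid\psi_x=0]\le2\Delta p\,\E[\sqrt\Delta+Z_x;\,\cN_x]\le Cp\,\P[\cN_x].
\end{equation}

\smallskip\noindent
{\it Proof of \eqref{d1}.} Here $q=0$, so the open vertices are the positive ones. Thus $\cP_e$ is the event that $\cA$ fails and that $e$ has one end in $\cC(O)$ and the other in $\cC(T)$. On this event the mark of $e$ is pivotal for $\cA$. By Russo's formula,
\begin{equation}\label{dp}
\partial_p\Theta\ge\sum_e\P[\cP_e].
\end{equation}
Let $e=\{x,y\}$. Apply Lemma \ref{two} with $\cH=\cA^c\cap\{x\in\cC(A)\}$, for $(A,A')=(O,T)$ and for $(A,A')=(T,O)$. The two events $\cG$ form a partition of $\cP_e$, so that $\E[\psi_y;\cP_e]\le2H\,\P[\cP_e]$. The same holds for $\psi_x$. The first term in \eqref{russo} is therefore at most $C\partial_p\Theta$.

Suppose now that $\cN_x$ occurs and that $x$ is positive. If $x\in O\cup T$ and no edge at $x$ is marked, then $\cP_e$ occurs for some edge $e$ at $x$. If $x\notin O\cup T$, choose an edge from $x$ to $\cC_x(O)$. If it is the only marked edge at $x$, then $\cP_e$ occurs for any edge $e$ from $x$ to $\cC_x(T)$. In both cases, the required marks have conditional probability at least $p2^{-\Delta}$. Using \eqref{i1}, we obtain
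\[ p\,\P[\cN_x]\le2^{\Delta+1}\sum_{e\ni x}\P[\cP_e]. \]
Together with \eqref{jump} and \eqref{dp}, this bounds the second term in \eqref{russo} by $C\partial_p\Theta$.

\smallskip\noindent
{\it Proof of \eqref{d2}.} Here $p=1$, so an edge is open exactly when its ends are open. The mark of $x$ is pivotal for $\cA$ if and only if $\cN_x$ occurs and $x$ is negative. By Russo's formula and \eqref{i1},
\[ \partial_q\Theta=\frac12\sum_x\P[\cN_x]. \]
By \eqref{jump}, the second term in \eqref{russo} is at most $C\partial_q\Theta$.

Since all edges are marked, $\cP_e$ can occur only if the ends $x,y$ of $e$ are negative. Declaring $e$ uncut then has the same effect as erasing the marks of $x$ and $y$. Erase them one after the other. On $\cP_e$, either the mark of $x$ is pivotal, or the mark of $y$ is pivotal once that of $x$ is erased. As $x$ is unmarked with probability at least $1/2$, we get
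\begin{align*}
\E[|\psi_x+\psi_y|;\,\cP_e]&\le\E[|\psi_x|+|\psi_y|;\,\cN_x]+2\,\E[|\psi_x|+|\psi_y|;\,\cN_y]\\
&\le C\big(\P[\cN_x]+\P[\cN_y]\big),
\end{align*}
by \eqref{i2} and Proposition \ref{tight}. Summing over $e$ gives \eqref{d2}.
\end{proof}

\subsection{Proof of items (1) and (2) of Theorem \ref{main}.}
Take $H=1$ and $h_0=1/(2C_0)$. Let $0\le h<h_0$. By \eqref{d1}, the function
\[ p\in[0,1/2]\longmapsto\Theta(h-h_0+p/C_0,\,p,\,0) \]
is non-decreasing. Using \eqref{e2} and \eqref{e1}, we find
\[ \P[o\lra T\text{ in }\{\varphi^\Lambda>h\}]\ge\Theta(h,\tfrac12,0)\ge\Theta(h-h_0,0,0)\ge\P[|\varphi_o|\le h_0-h]. \]
For $h>0$, the left hand side is at most $\P[o\lra T\text{ in }\cV_\Lambda^{h^2/2}]$ by \eqref{e3}. These connection events involve only the sites of $B(o,R+1)$. We let $L\to\infty$, then $R\to\infty$, and obtain \eqref{theta}, the first inequality being trivial for $h=0$. By {\bf (H1)}, $\varphi_o$ has finite variance, so the right hand side of \eqref{theta} is positive. This proves (1).

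Assume now that $h_*<\infty$. Take $H=h_*+1$ and $\delta=1/(2C_0)$. Let $0<h<h_*$, and choose $o$ which belongs with positive probability to an infinite component of $\{\varphi>h\}$. By \eqref{d2}, the function $q\mapsto\Theta(h+q/C_0,1,q)$ is non-decreasing on $[0,1/2]$. With $u=(h+\delta)^2/2$, \eqref{e3} and \eqref{e2} give
\[ \P[o\lra T\text{ in }\cV^u_\Lambda]\ge\Theta(h+\delta,1,\tfrac12)\ge\Theta(h,1,0)=\P[o\lra T\text{ in }\{\varphi^\Lambda>h\}]. \]
Taking the same limits, we see that $\cV^u$ percolates. Since $\delta$ does not depend on $h$, we may let $h$ increase to $h_*$. Thus $\sqrt{2u_*}\ge h_*+\delta$, which proves (2). \qed

\section{Behavior of the field near a pivotal point}\label{pivot}

We now prove Lemma \ref{two} and Proposition \ref{tight}. The marks are fixed throughout the section.

\subsection{Proof of Lemma \ref{two}.}

\subsubsection{One sign cluster}
Let $K$ be as in Proposition \ref{markov}. Let $y\in\Lambda\setminus K$ have a neighbor in $K$, and let $w\notin K$ be a vertex. Assume that $w=\partial$ or $\partial\in K$. We claim that
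\begin{equation}\label{one}
\E_K[\psi_y;\,y\in K_w,\,\psi_y>0]\le2H\,\P_K[y\in K_w,\,\psi_y>0].
\end{equation}
Let $\sigma^2$ be the variance of $\psi_y$ under $\P_K$. Since $y$ has a neighbor in $K$, we have $\sigma\le1$. This is why no bound on the Green function is needed.

Suppose that $\partial\in K$. Then $(\psi_w,\psi_y)$ is a centered Gaussian vector, with some correlation $r\ge0$. By \eqref{odd},
\[ \E_K[|\psi_y|;\,y\in K_w]=\sqrt{2/\pi}\;r\sigma,\qquad\P_K[y\in K_w]=\frac2\pi\arcsin r\ge\frac{2r}\pi . \]
By symmetry, the restriction $\psi_y>0$ halves both quantities. So \eqref{one} holds with the constant $\sqrt{\pi/2}$.

Suppose that $w=\partial$. If $h\ge0$, both sides of \eqref{one} vanish. If $h<0$, the vertices of $K_\partial$ are positive. Let $m\in[0,H]$ be the mean of $\psi_y$, and let $N$ be a standard normal variable. By \eqref{odd},
\[ \E_K[\psi_y;\,y\in K_\partial]=m,\qquad\P_K[y\in K_\partial]=\P[\sigma|N|\le m]\ge\tfrac12\min(m,1), \]
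and \eqref{one} follows.

\subsubsection{Exploration of a cluster}
To \emph{explore} a set $A\subset\bar V$, we put its vertices in a queue, with $\partial$ in first position if $\partial\in A$. At each step we examine the first vertex $w$ of the queue not yet examined. We reveal $K_w$, unless this was done before. This tells us whether $w$ is open. If it is, we append to the queue all the vertices joined by a marked edge to a vertex of $K_w$. We stop when the whole queue has been examined.

If $w$ is open, the vertices of $K_w$ are open and joined to $w$ by open edges. An open edge which is not marked has its two ends in the same sign cluster. Hence $\cC(A)$ consists of the vertices of the clusters $K_w$, for $w$ examined and open. In particular:
\begin{itemize}
\item[(a)] the exploration determines $\cC(A)$, and at its end every vertex of $\cC(A)$ has been revealed;
\item[(b)] a positive vertex revealed for the first time during the exploration belongs to $\cC(A)$.
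\end{itemize}

\subsubsection{Summation over the steps}
If $\cH$ is defined with the event $\{x\text{ isolated}\}$, we begin by revealing $K_x$, which does not contain $y$ when $\cH$ occurs. In both cases, we next explore $A$. At this point $\cH$ is determined, and on $\cH$ the vertex $x$ has been revealed. We then explore $A'$. Let $w_1,w_2,\dots$ be the examined vertices whose sign clusters are newly revealed in this last exploration. Let $K^k$ be the set revealed just before $w_k$ is examined.

By (a) and (b), $\cG\cap\{\psi_y>0\}$ is the disjoint union over $k$ of the events
\[ \cH\cap\{w_k\text{ exists},\ y\notin K^k\}\cap\{y\in K_{w_k},\ \psi_y>0\}. \]
The first two events in this intersection are determined before $K_{w_k}$ is revealed. When they occur, $x\in K^k$. Moreover $w_k=\partial$ or $\partial\in K^k$, since $\partial\in A\cup A'$ and $\partial$ comes first in its queue. We can thus apply \eqref{one} conditionally on the past, for each $k$. Summing over $k$ proves the lemma. \qed

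\subsection{Proof of Proposition \ref{tight}.}
Since $\cN_x$ does not depend on the marks of the edges at $x$, we may assume that these edges are unmarked. Then $\cC_x(A)=\cC(A\setminus\{x\})$ when $x$ is isolated.

\subsubsection{Positive part}
Apply Lemma \ref{two} with $y=z$, $A=O\setminus\{x\}$, $A'=T\setminus\{x\}$ and
\[ \cH=\{x\text{ is isolated},\ x\text{ touches }O,\ \cC_x(O)\cap T=\emptyset\}. \]
If $z\in\cC_x(T)$, then $x$ touches $T$. Hence $\cG=\cN_x\cap\{z\in\cC_x(T)\}$, and
\[ \E[\psi_z^+;\,\cN_x,\,z\in\cC_x(T)]\le2H\,\P[\cN_x]. \]
The same argument applies with $O$ and $T$ exchanged.

For the remaining case, reveal $K_x$ and explore $A$ and $A'$. This determines $\cN_x$. On $\cN_x$, if $z$ is positive and lies outside $\cC_x(O)\cup\cC_x(T)$, then it has not been revealed, by (b). When $z$ is not revealed, the conditional expectation of $\psi_z^+$ is at most $H+1$ by Proposition \ref{markov}. Adding the three cases,
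\begin{equation}\label{plus}
\E[\psi_z^+;\,\cN_x]\le(5H+1)\,\P[\cN_x].
\end{equation}

\subsubsection{Negative part: decomposition}
A negative vertex of $\cC_x(O)$ is isolated. By \eqref{i2}, applied at $z$,
\begin{equation}\label{minus1}
\E[\psi_z^-;\,\cN_x,\,z\in\cC_x(O)]\le\P[\cN_x].
\end{equation}
It remains to show that
\begin{equation}\label{minus2}
\E[\psi_z^-;\,\cN_x,\,\cC_x(O)=D]\le C\,\P[\cN_x,\,\cC_x(O)=D]
\end{equation}
for every value $D\not\ni z$ that $\cC_x(O)$ can take on $\cN_x$. If $x=o$, the only such value is $D=\emptyset$. Otherwise $D$ is a subset of $B(o,R)\setminus\{x\}$ which contains $o$ and a neighbor of $x$.

Fix $D$, and set $U=\bar V\setminus(D\cup\{x\})$. Let $S$ be the set of vertices of $U$ joined to $D$ by a marked edge. Reveal the sign clusters of the vertices of $D\cup\{x\}$, and no others. Call their union $K$. Then
\[ \cN_x\cap\{\cC_x(O)=D\}=\cH\cap\cD\cap\cU, \]
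where the three events are defined as follows.
\begin{itemize}
\item $\cH$: $x$ is isolated, $K$ contains no vertex of $U$, and the vertices of $D$ are open and joined to $o$ by open paths inside $D$.
\item $\cD$: no vertex of $S$ is open.
\item $\cU$: either $x\in T$, or some open neighbor of $x$ is joined to $T$ by an open path inside $U$, possibly of length zero.
\end{itemize}
The event $\cH$ is determined by what has been revealed. From now on we assume that it occurs, and we work under $\P_K$. An edge from $v\in U$ to $D\cup\{x\}$ is cut, and it acts as a shorter edge from $v$ to a point where the field is $0$. We call the edges with both ends in $U$ \emph{intact}. They do not meet $K$.

\subsubsection{Negative part: comparison}
Let $\Gamma$ be the union of $S$ and of the intact edges having an end in $S$. Set
\[ \cJ=\{\psi<0\text{ on }\Gamma\}. \]
The compact set $\Gamma$ is disjoint from $K\cup\{\partial\}$, so that $\P_K[\cJ]>0$. We claim that
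\begin{equation}\label{comp}
\E_K[\psi_z^-;\,\cD\cap\cU]\le\E_K[\psi_z^-\mid\cJ]\ \P_K[\cD\cap\cU].
\end{equation}

Up to a null event, an unmarked vertex $v\in U\cap\Lambda$ fails to be open exactly when $\psi_v<0$. A marked one fails to be open exactly when $\psi<0$ on the whole of some intact edge at $v$. Therefore $\cU$ is an increasing event, and $\cD$ depends only on the set $\Gamma\cap\{\psi<0\}$. This set does not change when we take the maximum of $\psi$ with a function that is negative on $\Gamma$. Hence
\begin{equation}\label{lattice}
\alpha\in\cD\cap\cU,\ \ \beta\in\cJ\quad\Longrightarrow\quad\alpha\vee\beta\in\cD\cap\cU,\ \ \alpha\wedge\beta\in\cJ .
\end{equation}

To reduce to finite dimension, divide each intact edge into $2^n$ equal parts. In the three events, check the conditions ``$\psi<0$ on $e$'' and ``$\psi>0$ on $e$'' only at the division points, ends included. Property \eqref{lattice} still holds. The values of $\psi$ at these points and at the vertices of $U$, with $\partial$ excluded, have a Gaussian density $f$. The off-diagonal entries of its inverse covariance are nonpositive, so that $f(\alpha\vee\beta)f(\alpha\wedge\beta)\ge f(\alpha)f(\beta)$. Proposition \ref{holley} applies to $f$ conditioned on $\cD\cap\cU$ and to $f$ conditioned on $\cJ$. Since $\psi_z^-$ is a decreasing function, we get \eqref{comp} for the discretized events. The maximum and the minimum of $\psi$ on an intact edge are a.s.\ nonzero, so the indicators converge a.s.\ as $n\to\infty$. This proves \eqref{comp}.

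\subsubsection{Negative part: maximum principle}
Write $\chi=-\psi$ and $\E'=\E_K[\,\cdot\mid\cJ]$. Let $W$ be the set of vertices of $\Gamma$, and set
\[ M=\max\Big(H,\ \max_{v\in W}\E'[\chi_v]\Big)<\infty . \]
Let $w\in U$ be at graph distance at most $3$ from $D\cup\{x\}$. This includes $z$ and all the neighbors of $W$ in $U$. Given the field on $\Gamma$, $\chi_w$ is Gaussian with variance at most $3$. Its mean is a convex combination of $0$, $h$ and the positive numbers $\chi_v$, $v\in W$, with weights that depend only on $K$. Hence
\begin{equation}\label{near}
\E'[\chi_w^+]\le M+1 .
\end{equation}

Let $v\in W$. Given $\cJ$ and the values at all the other vertices, $\chi_v$ has a density on $(0,\infty)$ proportional to
\[ f_v(s)=e^{-c'(s-a)^2/2}\prod_{\{v,w\}\text{ edge of }\Gamma}\big(1-e^{-2c_{vw}\chi_ws}\big),\qquad a=\frac1{c'}\sum_{w\in U}c_{vw}\chi_w . \]
Here $c'\ge c_v\ge1$ is the total conductance at $v$, once the edges meeting $K$ are shortened. The product has at most $\Delta$ factors, and the logarithmic derivative of each of them is at most $1/s$. The identity $\int_0^\infty(sf_v(s))'\,ds=0$ then shows that the conditional expectation of $\chi_v(\chi_v-a)$ is at most $1+\Delta$. By Jensen's inequality, the conditional mean $\mu$ of $\chi_v$ satisfies $\mu(\mu-a)\le1+\Delta$, so that $\mu\le a^++\sqrt{1+\Delta}$. Therefore
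\begin{equation}\label{mean}
\E'[\chi_v]\le\sum_{w\in U}\frac{c_{vw}}{c_v}\,\E'[\chi_w^+]+\sqrt{1+\Delta}.
\end{equation}

Set $b=1+\sqrt{1+\Delta}$. By {\bf (H2)}, $c_{vw}/c_v\ge1/\Delta$ for every neighbor $w$ of $v$. A vertex $v\in S$ has a neighbor in $D$, which is absent from the sum in \eqref{mean}. With \eqref{near}, this gives
\[ \E'[\chi_v]\le(1-\Delta^{-1})M+b,\qquad v\in S. \]
A vertex of $W\setminus S$ has a neighbor in $S$. Using the last bound for this neighbor and \eqref{near} for the others, we find
\[ \E'[\chi_v]\le(1-\Delta^{-2})M+2b,\qquad v\in W. \]
It follows that $M\le\max(H,2b\Delta^2)$. By \eqref{near}, $\E_K[\psi_z^-\mid\cJ]\le C$. We insert this in \eqref{comp} and integrate over $\cH$ to obtain \eqref{minus2}. Summing over $D$, and adding \eqref{minus1} and \eqref{plus}, we get Proposition \ref{tight}. \qed

\section{Critical parameters upper bound}\label{UB}

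The third item of Theorem \ref{main} rests on the following Gaussian statement, proved at the end of the section.

\begin{theo}\label{gauss}
Assume {\bf (H1--3)}. Let $\varphi^1,\varphi^2$ be two free fields on $G$, defined on the same probability space, with an arbitrary joint law. If $a>10\,\Sigma$, then the set $\{|\varphi^1|+|\varphi^2|\ge a\}$ does not percolate.
\end{theo}

By Theorem \ref{iso}(1), we can construct $\ell^u$ and two free fields $\gamma,\varphi$ on one probability space so that
\[ \ell^u_x+\tfrac12\gamma_x^2=\tfrac12(\varphi_x-\sqrt{2u})^2\qquad\text{for all }x\in V. \]
At a vacant site, $|\gamma_x|=|\varphi_x-\sqrt{2u}|$. Hence
\[ \cV^u\subset\{|\gamma|+|\varphi|\ge\sqrt{2u}\}, \]
and Theorem \ref{gauss} gives $\sqrt{2u_*}\le10\,\Sigma$.

Let now $G$ be transient and quasi-transitive, with unit conductances. Then {\bf (H2)} holds. To check {\bf (H3)}, we use two classical facts about quasi-transitive graphs, which come from the work of Gromov, Trofimov and Varopoulos; see \cite[Sections 5 and 14]{Wo}.
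\begin{itemize}
\item Either $|B(o,r)|\asymp r^k$ for some integer $k$, or $|B(o,r)|/r^k\to\infty$ for every $k$. In the first case, transience forces $k\ge3$.
\item If $\inf_{r\ge1}|B(o,r)|/r^k>0$, then $\sup_xQ^n(x,x)=O(n^{-k/2})$. In particular, $\sigma_j=O(2^{j(2-k)/4})$.
\end{itemize}
If the growth is polynomial, we get $\sigma_j=O(2^{-j/4})$ and $\log v_j=O(j)$. Otherwise, the choice $k=6$ gives $\sigma_j=O(2^{-j})$, while $\log v_j=O(2^j)$ because the degrees are bounded. In both cases $\Sigma<\infty$, and \eqref{strict} follows from the three items of Theorem \ref{main}.

\medskip
\noindent{\em Proof of Theorem \ref{gauss}.}
The operator $Q$ is self-adjoint and nonnegative on $\ell^2(V,c)$, so the kernels $g_j$ of \eqref{gj} are covariances. Their sum is $g$, and $g_j(x,y)=0$ when $d(x,y)\ge2^j$. After enlarging the probability space, we can write
\[ \varphi^i=\sum_{j\ge0}\varphi^{i,j},\qquad i=1,2, \]
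where, for each fixed $i$, the fields $\varphi^{i,j}$ are independent centered Gaussian fields with covariances $g_j$. Call a triple $(x,i,j)$ \emph{bad} if
\[ |\varphi^{i,j}_x|\ge5\sigma_j\sqrt{\log v_j}. \]
This has probability at most $v_j^{-12}$. If $|\varphi^1_x|+|\varphi^2_x|\ge a$, then $(x,i,j)$ is bad for some $(i,j)$.

For each $(i,j)$, consider the vertices $x$ such that $(x,i,j)$ is bad, and select among them a maximal family with mutual distances at least $2^j$. To a selected triple $(z,i,j)$ we attach the ball $B(z,2^j)$. We say that two selected triples are adjacent if their balls intersect. Since $v_j\ge2^j+1$, the series $\sum_jv_j^{-11}$ converges. By the Borel--Cantelli lemma, a.s.\ every vertex lies in finitely many of these balls. The graph of selected triples is thus locally finite.

By maximality, each vertex of $\{|\varphi^1|+|\varphi^2|\ge a\}$ lies, together with all its neighbors, in one of the balls. Suppose that $o$ belongs to an infinite component of this set. Then, for every $n$, there is a chain of $n$ distinct selected triples $(z_k,i_k,j_k)$, each adjacent to the next, with $o\in B(z_1,2^{j_1})$.

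Fix the labels $(i_k,j_k)$. There are at most $v_{j_1}$ choices for $z_1$, and at most $v_{j_k}v_{j_{k+1}}$ choices for $z_{k+1}$ given $z_k$. This makes at most $\prod_kv_{j_k}^2$ chains. We only need to count those in which two centers with the same label $(i,j)$ are at distance at least $2^j$. In such a chain, the events ``$(z_k,i_k,j_k)$ is bad'' with $i_k=1$ are independent, and so are those with $i_k=2$. By the Cauchy--Schwarz inequality, all the triples are bad with probability at most $\prod_kv_{j_k}^{-6}$. Summing over the labels,
\[ \P\big[o\lra\infty\text{ in }\{|\varphi^1|+|\varphi^2|\ge a\}\big]\le\Big(2\sum_{j\ge0}(2^j+1)^{-4}\Big)^n\le2^{-n}. \]
Since $n$ and $o$ are arbitrary, Theorem \ref{gauss} is proved. \qed

\end{document}
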